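\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,theorem}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\nc}{{\sf\bfseries nc}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\Nm}{\op{Nm}}
\newcommand{\ev}{\op{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pf}{\noindent{\bfseries Proof.}\ }
\newcommand{\epf}{\ \hfill $\Box$\medskip}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
{\theorembodyfont{\rmfamily} \newtheorem{ex}[theo]{Example}}
\numberwithin{equation}{subsection}

\begin{document}

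\title{{\bfseries The exponential type conjecture \\ for compact symplectic manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the quantum connection of an arbitrary compact symplectic manifold is of exponential type, and that its regular constituents have quasi-unipotent monodromy. This holds for big quantum cohomology over the Novikov field, with no K\"ahler, positivity or convergence hypothesis. It settles the exponential type part of the $A$-model conjecture of Katzarkov, Kontsevich and Pantev, including the non-K\"ahler case in which they thought it might fail. We approximate the connection by a $q$-difference equation with $p$-adically integral coefficients, and show that a fractional exponent would force too much ramification in the spectrum of this equation at a $p$-th root of unity.
\end{abstract}

\tableofcontents

\section{Introduction}

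Katzarkov, Kontsevich and Pantev conjectured that the genus zero Gromov-Witten invariants of a compact symplectic manifold define a non-commutative (\nc) Hodge structure of exponential type \cite[Conjecture~3.4]{KKP}. The de Rham part of this structure is the quantum connection, which lives on the $u$-line and has a double pole at $u=0$. In general the formal solutions of such a connection involve factors $\exp(cu^{-r})$ with fractional $r$. Exponential type means that only $r=1$ occurs. Much of the theory depends on this property: it is what allows one to describe Betti data by constructible sheaves, to glue \nc-Hodge structures from regular ones, and to formulate Gamma conjectures beyond the semisimple case \cite{SS}. It also enters recent work on rationality \cite{CCKKM}. When the conjecture was made, its authors pointed out that it could be false for non-K\"ahler manifolds \cite[Remark~3.5(ii)]{KKP}.

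We show that it is true for every compact symplectic manifold, for the big quantum product as well as the small one, and that the exponents of the regular constituents are rational (Theorem~\ref{theo:main}). This is one of the three axioms that make up the conjecture. The opposedness axiom is the one that really fails outside K\"ahler geometry (Example~\ref{ex:KT}). We prove nothing about the $\QQ$-structure axiom.

The monotone case is known. Pomerleano and Seidel \cite{PS1} treated monotone manifolds with a suitable anticanonical divisor, and Chen \cite{Chen} treated all monotone manifolds; see also \cite{PS2}. Hugtenburg \cite{Hu} checked a family of non-K\"ahler monotone examples. The general proofs reduce the small quantum connection modulo $p$ and use Katz's theorem \cite{Katz} on nilpotent $p$-curvature. The relation between $p$-curvature and quantum Steenrod operations has since been established for semipositive manifolds by Rezchikov \cite{Re}; see also \cite{Se}. For a general symplectic manifold this strategy has no starting point. Multiple covers give the Gromov-Witten invariants unbounded denominators, so the connection need not have a reduction modulo any prime.

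Our way around this is to give up the connection and keep only an approximation to it. For a large prime $p$ we construct a $q$-difference equation over $\ZZ_p$ that agrees with the exponential of the quantum connection to any order prescribed in advance. When $q$ is a primitive $p$-th root of unity $\zeta$, the $p$-th iterate of the difference operator is a matrix. We show that this matrix satisfies an equation of degree at most $2\dim H^\bullet(X)$ whose coefficients do not involve $\zeta$. A factor $\exp(cu^{-r})$ with $0<r<1$ would put two of its eigenvalues at distance $|\zeta-1|^{p(1-r)}$, up to a power of the Novikov variable. That requires a ramification index comparable to $p$, which is a contradiction.

Several ingredients have precedents. Graph spaces and their localization are due to Givental \cite{Gi}, and the $q$-difference structure of algebraic quantum K-theory to Givental-Tonita \cite{GT} and Iritani-Milanov-Tonita \cite{IMT}. Twisting by a formal group law goes back to Coates-Givental \cite{CG}. Our $p$-adic index is an explicit height one relative of the Morava-local invariants of Abouzaid-McLean-Smith \cite{AMS2}, whose localization is studied in \cite{Yan}. Our line bundle $\cL$ is a version of the trace line of \cite{Re}. The spectrum of the iterated difference operator at a root of unity was described for quiver varieties and quasimaps by Koroteev-Smirnov \cite{KS} and Bai-Lee \cite{BL}. The degeneration in section~\ref{ssec:root} is modelled on the quantum Cartan relation \cite{Wi}. Chen also uses the primes to obtain rationality of exponents.

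After stating the results in section~\ref{sec:A}, we give the proof in three parts. The first part, section~\ref{sec:index}, defines a $p$-adic index for global Kuranishi charts. All the analysis that we use is imported there from \cite{AMS1,AMS2,HS,Hi}. The second part, section~\ref{sec:difference}, constructs the difference equation and bounds its spectrum. The third part, section~\ref{sec:formal}, is pure algebra and derives the contradiction.

\section{$A$-model connections} \label{sec:A}

\subsection{\bfseries The quantum connection}

\subsubsection{\bfseries Notation}
Let $(X,\omega)$ be a compact symplectic manifold of dimension $2n$, without boundary, and let $J$ be a tame almost complex structure. Put $H=H^\bullet(X,\QQ)$, $N=\dim H$ and $c_1=c_1(T_X)$. We write $(\ ,\ )$ for the Poincar\'e pairing, and $\Gr$ for the operator equal to $(k-n)/2$ on $H^k$. Choose a homogeneous basis $\phi_a=ch(\xi_a)$ of $H$, with $\xi_a\in K^\bullet(X)$. The indices of the even basis elements will be called {\em\bfseries colours}. For a colour $a$ put $w_a=1-\frac12\deg\phi_a$.

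A {\em\bfseries degree} is a pair $d=(\beta,m)$, where $\beta\in H_2(X,\ZZ)/\text{torsion}$ is a sum of classes of $J$-holomorphic spheres, and $m=(m_a)$ assigns a non-negative integer to each colour. Set
\[
Q^d=Q^\beta\prod t_a^{m_a},\qquad |d|=\omega(\beta)+\sum m_a,\qquad w(d)=c_1(\beta)+\sum m_aw_a .
\]
There are finitely many degrees with $|d|$ bounded. We write $R[[Q]]$ for the ring of formal series in the $Q^d$ over a ring $R$, and $D$ for the derivation $Q^d\mapsto w(d)Q^d$.

Let $\cM_k(d)$ be the moduli space of genus zero stable maps to $X$ of class $\beta$, with $k$ ordered marked points and $m_a$ unordered marked points of each colour $a$. Let $\langle\ \cdots\ \rangle_d$ be the integral over its virtual class, with $\phi_a$ inserted at each point of colour $a$. Virtual classes are those defined by global Kuranishi charts \cite{AMS2,HS}. They satisfy the Kontsevich-Manin axioms and the virtual localization formula \cite{Hi}. The big quantum product is $(x*y,z)=\sum_dQ^d\langle x,y,z\rangle_d$. Put
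\[
U=\Big(c_1+\sum w_at_a\phi_a\Big)*\ =\ \sum_d U_dQ^d .
\]
The operator $U$ is self-adjoint, $\Gr$ is skew-adjoint, and $U_0=c_1\cup$ is nilpotent. The dimension formula gives
\begin{equation} \label{eq:homog}
[\Gr,U_d]=(1-w(d))U_d .
\end{equation}

\subsubsection{\bfseries Points over the Novikov field}
Let $\Lambda$ be the field of series $\sum a_iT^{\lambda_i}$ with $a_i\in\CC$ and real $\lambda_i\to+\infty$. It is algebraically closed, and we denote its valuation by $\op{val}$. A {\em\bfseries point} $\rho$ of big quantum cohomology consists of a homomorphism $H_2(X,\ZZ)/\text{torsion}\to\Lambda^\times$ with $\op{val}\rho(\beta)=\omega(\beta)$, and of values $t_a\in\Lambda$ of positive valuation (zero is allowed). It sends $Q^d$ to an element $\rho(d)$ with $\op{val}\rho(d)\geq c|d|$ for some $c>0$. Hence it sends $U$ to a matrix $U_\rho$ over $\Lambda$, whose eigenvalues have positive valuation. The {\em\bfseries quantum connection} at $\rho$ is
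\[
\nabla_{\frac{\partial}{\partial u}}=\frac{\partial}{\partial u}-u^{-2}U_\rho+u^{-1}\Gr .
\]
The connection of \cite[Section~3.1]{KKP} is the case $\rho(\beta)=T^{\omega(\beta)}$, $t=0$. The variable called $q$ there is our $T$.

\subsection{\bfseries The main theorem}

Write $\boldsymbol{\cE}^{f}$ for the rank one connection $d-df$.

\begin{theo} \label{theo:main}
For every compact symplectic manifold $X$ and every point $\rho$ there is an isomorphism
\[
\big(H\otimes\Lambda((u)),\nabla\big)\ \cong\ \bigoplus_{c}\boldsymbol{\cE}^{-c/u}\otimes\mathcal{R}_c ,
\]
where $c$ runs over the eigenvalues of $U_\rho$, and each $\mathcal{R}_c$ has a regular singularity with rational exponents.
\end{theo}

When the quantum product converges, as is assumed in \cite{KKP}, we get the statement over $\CC$.

\begin{cor} \label{cor:conv}
Suppose the small quantum product converges absolutely for small $T>0$. Then for all sufficiently small $T>0$ the complex connection $\nabla$ is of exponential type, and its regular constituents have quasi-unipotent monodromy. If $[\omega]$ is integral, this holds for all small complex $T\neq0$.
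\end{cor}
\pf Truncate the isomorphism of the theorem and its inverse. We get matrices $g,h$ of Laurent polynomials in $u$ with
\[
hg=1+O(u^2),\qquad h\,\nabla_{\frac{\partial}{\partial u}}(g)=-u^{-2}C+u^{-1}B+O(1),
\]
where $C$ is diagonal and $B$ is upper triangular with rational diagonal. Conversely these equations imply the conclusion, as one sees by splitting the connection along the eigenspaces of $C$.

Fix the diagonal of $B$ and a bound for the degrees of $g$ and $h$. The matrices $U$ for which the equations can be solved form a constructible set defined over $\QQ$. So $U_\rho$ lies in a subset of it of the form $\{f_1=\dots=f_k=0,\ f\neq0\}$. The series $f_i(U_\rho)$ vanish identically. The series $f(U_\rho)$ is non-zero and absolutely convergent, so it has no small zeros. \epf

The next example shows that the whole of \cite[Conjecture~3.4]{KKP} cannot hold in this generality. It is elementary and is probably known to experts.

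\begin{ex} \label{ex:KT}
Let $X$ be the Kodaira-Thurston manifold. It has an invariant coframe with $de_1=de_2=de_3=0$ and $de_4=e_1\wedge e_2$, and the symplectic form $\omega=e_1\wedge e_4+e_2\wedge e_3$. It is aspherical and $T_X$ is a trivial complex bundle, so the quantum product is the cup product and the Gamma class is $1$. The form $\omega\wedge e_1$ is exact. Hence $a=[e_1]$ spans a direct summand of the graded $\QQ[\omega]$-module $H$, and so a direct summand of the connection with its rational structure. Its flat section is $u^{1/2}a$. On the unit circle, complex conjugation therefore sends $a$ to a constant multiple of $ua$. The bundle on $\PP^1$ in the opposedness axiom thus has a summand of degree $\pm1$, and is non-trivial for every $T$.
\end{ex}

\section{A $p$-adic index for moduli of stable maps} \label{sec:index}

\subsection{\bfseries Global charts}

\subsubsection{\bfseries The construction}
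Let $\Gamma$ be a compact Lie group. A {\em\bfseries $\Gamma$-chart} consists of:
\begin{itemize}
\item an extension $1\to G\to\widehat G\to\Gamma\to1$ of compact Lie groups;
\item a $\widehat G$-manifold $\cT$ on which $G$ has finite stabilizers;
\item an equivariant vector bundle $\cE\to\cT$ with an equivariant section $\mathfrak{s}$ whose zero set is compact;
\item an equivariant stable complex structure on $T^{\vir}=T\cT-\op{Lie}G-\cE$.
\end{itemize}
It presents the space $\mathfrak{s}^{-1}(0)/G$. Equivalence of charts is generated by shrinking $\cT$, by adding the same vector bundle to $\cT$ and to $\cE$, and by replacing $\cT$ with a principal bundle over it while enlarging $G$.

We need charts for genus zero stable maps to $Y=X\times Z$, where $Z$ is a smooth projective variety with a holomorphic action of $\Gamma$. We recall their construction from \cite[Sections~4 and~6]{AMS1} and \cite[Section~4]{AMS2}; see also \cite{HS,Hi}.

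Choose an equivariant Hermitian line bundle $L$ with connection on $Y$, whose curvature tames the almost complex structure. If $f:C\to Y$ is a stable map of $L$-degree $k$, then $f^*L$ is a globally generated holomorphic line bundle and $h^0(f^*L)=k+1$. A {\em\bfseries framing} is a basis of $H^0(f^*L)$. It identifies $C$ with a fiber of the universal curve over a smooth variety $\mathcal F$ of marked rational curves in $\PP^k$. Put $G=U(k+1)\times\prod S_{m_a}$.

Next choose a finite dimensional complex representation $W$ of $G\times\Gamma$, and an equivariant linear map $\lambda$ from $W$ to the $T_Y$-valued fiberwise $(0,1)$-forms on the product of $Y$ with the universal curve. The forms are to be supported away from nodes and marked points. The space $\cT$ consists of the framed smooth maps $f$ and the vectors $w\in W$ with $\bar\partial f+\lambda(w)=0$, near the locus $w=0$. The section $\mathfrak{s}$ records $w$ and the logarithm of the Gram matrix of the framing.

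We take the following facts from the cited papers.
\begin{itemize}
\item For large $W$, the linearization of the equation with fixed domain is surjective along $\mathfrak{s}^{-1}(0)$. One can also make evaluation at the marked points submersive.
\item For any holomorphic family of nodal curves over a manifold, the solutions with surjective linearization form a topological manifold. It is fiberwise smooth over the base, and its vertical tangent bundle is the kernel of the linearization.
\item If a compact group preserves all the data, then after adding a representation to $\cT$ and $\cE$ this manifold has an equivariant smooth structure. Its tangent bundle is the sum of the vertical bundle and the tangent bundle of the base. Deforming the linearization to its complex linear part gives the stable complex structure.
\end{itemize}
The group $\Gamma$ needs no separate treatment, since it preserves the equation and we apply these facts to $G\times\Gamma$.

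\subsubsection{\bfseries Cutting along nodes}
The next lemma is the comparison behind the splitting axiom. We recall the argument in order to keep track of symmetries.

\begin{lemma} \label{lemma:cut}
{\em\bfseries (a)} Up to equivalence the $\Gamma$-chart is independent of $L$ and $W$.

\noindent{\em\bfseries (b)} Suppose an invariant open subset of $Z$ is an equivariant product $Z'\times Z''$, and the curves in it are constant in $Z''$. There the chart is equivalent to the product of $Z''$ with the chart for $X\times Z'$.

\noindent{\em\bfseries (c)} Consider stable maps with a distinguished set of nodes, cutting the curve into pieces of given degrees. The chart induced on this stratum is equivalent to the fiber product, over copies of $Y$, of the charts of the pieces. The equivalence respects $\Gamma$, also when $\Gamma$ permutes the pieces. On the stratum, $T^{\vir}$ of the whole moduli space is $T^{\vir}$ of the fiber product plus the smoothing lines of the nodes.
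\end{lemma}
\pf Two operations change a chart into an equivalent one.

The first adds a further framing, of the whole curve or of a piece. The framings form a principal $GL$-bundle. We add the unitary group to $G$ and the logarithm of the new Gram matrix to $\mathfrak{s}$. By polar decomposition this is a group enlargement followed by the addition of a vector bundle.

The second replaces $W$ by $W\oplus W'$, where $W'$ may depend on all the framings present. The old space is the fiberwise transverse zero set of the component $w'$. By an equivariant tubular neighborhood, this again adds a vector bundle. Both operations respect the deformation to the complex linear part, and so they respect stable complex structures.

Given two charts, add to each the framings and the perturbations of the other. The two results coincide, which proves (a). For (b), use $L$ and $W$ pulled back from $X\times Z'$. This is allowed because constant maps of genus zero curves to $Z''$ are unobstructed, and the chart is then a product.

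In (c) the induced chart is the pullback to the normalized stratum of $\mathcal F$. This stratum is smooth, and its normal bundle is the sum of the smoothing lines. Add to this chart the framings and perturbations of the pieces. Add to the fiber product the framing and perturbation of the whole curve. Again the results coincide. If we use the same data on pieces that are permuted, every step is equivariant. \epf

\subsection{\bfseries The index}

\subsubsection{\bfseries Definition}
Fix a prime $p$ and an embedding $\overline\QQ\subset\overline\QQ_p$. Consider the truncated logarithm
\[
\ell(y)=\sum_{k=1}^{p-1}\frac{(1-y^{-1})^k}{k}=(1-y^{-1})f(y).
\]
Here $f\in\ZZ_{(p)}[y^{-1}]$ and $f(1)=1$, and we have $\ell(e^x)=x+O(x^p)$. The value of $f$ at a root of unity of $p$-power order is a $p$-adic unit congruent to $1$.

Let $\cM$ be a $\Gamma$-chart and let $\gamma\in\Gamma$ have $p$-power order. Define $I_\gamma\cM$ as the disjoint union of the fixed point charts $(Z_G(g),\cT^g,\cE^g,\mathfrak{s})$. The union is over the $G$-conjugacy classes of those lifts $g\in\widehat G$ of $\gamma$ that have {\em $p$-power order}. It has a rational virtual class. On $\cT^g$ an equivariant bundle splits formally into lines with $g$-eigenvalue $\lambda$ and Chern root $x$. Define an additive class $ch_g$ and a multiplicative class $\tau_g$ by their values on such a line:
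\[
ch_g=\lambda e^x,\qquad \tau_g=\frac{x}{\ell(e^x)}\ \text{ if }\lambda=1,\qquad \tau_g=\frac1{\ell(\lambda e^x)}\ \text{ if }\lambda\neq1 .
\]

\begin{defi}
The {\bfseries $p$-adic index} of $V\in K_{\widehat G}(\cT)\otimes\ZZ_{(p)}$ at $\gamma$ is
\[
\chi_\gamma(\cM,V)=\int_{[I_\gamma\cM]^{\vir}}ch_g(V)\,\tau_g(T^{\vir})\ \in\overline\QQ_p .
\]
\end{defi}

It does not involve the smooth structure and is invariant under equivalences. For a fiber product over a $\Gamma$-manifold $B$, the chart $I_\gamma$ is the fiber product of the charts $I_\gamma$ over $B^\gamma$.

In our applications $\Gamma=\Gamma_0\times S^1$, where $\Gamma_0$ is trivial or is $\mu_p$, and we write $\gamma=(\zeta,q)$. Near $\mathfrak{s}^{-1}(0)$ there are only finitely many orbit types. So the image of a stabilizer in $S^1$ either has bounded order or is all of $S^1$. This gives the only form of localization we need:
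\begin{equation} \label{eq:loc}
\text{if $q$ has large order, then $I_{(\zeta,q)}\cM$ lies over the $S^1$-fixed locus of $\cT/G$.}
\end{equation}

\subsubsection{\bfseries Integrality}

\begin{lemma} \label{lemma:integral}
For fixed $\zeta\in\Gamma_0$, the function $q\mapsto\chi_{(\zeta,q)}(\cM,V)$ on roots of unity of $p$-power order is given by a power series in $\ZZ_p[\zeta][[q-1]]$.
\end{lemma}
\pf We have $\varprojlim\ZZ_p[q]/(q^{p^k}-1)=\ZZ_p[[q-1]]$. So it suffices to show that for a finite $p$-group $\Gamma$ the function $\gamma\mapsto\chi_\gamma$ is a $\ZZ_p$-combination of characters.

After adding a bundle we may assume that $\cE$ is complex and that the orbifold $\cT/G$ is stably complex. The Koszul complex of $\mathfrak{s}$ is a compactly supported K-class. Twist the Dirac operator by it and by a class $V'$. The index is a virtual representation of $\Gamma$. By the orbifold index theorem \cite{Kaw,Ve}, its character is given by the formula for $\chi_\gamma(\cM,V')$ with two changes: all lifts $g$ are summed over, and $\ell(y)$ is replaced by $1-y^{-1}$. We undo both changes by the choice of $V'$.

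Let the orders of all stabilizers divide $p^ab$, with $p\nmid b$, and put $h(y)=b^{-1}\sum_{j<b}y^{p^aj}$. For a faithful representation of $\widehat G$, the function $\epsilon(g)=\det h(g)$ belongs to $R(\widehat G)\otimes\ZZ_{(p)}$. On stabilizers it equals $1$ at the elements of $p$-power order and $0$ at all others.

Write $T^{\vir}=T^+-T^-$ with $T^\pm$ complex bundles. Let $F^\pm=\prod f(y_i)$, where the $y_i$ are the K-theoretic Chern roots of $T^\pm$. These are K-classes with coefficients in $\ZZ_{(p)}$. Put
\[
V'_k=\epsilon\,V\,F^-\sum_{j\leq k}(1-F^+)^j .
\]
If $g$ has $p$-power order, then $ch_g(1-F^+)$ is the sum of a nilpotent class and a number of positive $p$-adic valuation. So the geometric series converges $p$-adically to $ch_g(F^+)^{-1}$. Hence $\chi_\gamma(\cM,V)$ is the $p$-adic limit of the characters attached to the $V_k'$. The $\ZZ_p$-span of the characters is closed, and the lemma follows. \epf

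By Weierstrass preparation, a non-zero power series with bounded coefficients in a finite extension of $\QQ_p$ has finitely many zeros in the open unit disc. Therefore identities between such series and rational functions can be checked at $q$ of large $p$-power order.

\section{The difference equation} \label{sec:difference}

From now on $p>n+1$, and $p$ is so large that the matrix of the Poincar\'e pairing in the basis $\phi_a$ lies in $GL_N(\ZZ_{(p)})$. In particular $\tau_1(T_X)=1$. Let $\sigma$ be the substitution $Q^d\mapsto q^{w(d)}Q^d$.

\subsection{\bfseries Graph spaces}

\subsubsection{\bfseries Insertions} \label{sssec:insertions}
Consider stable maps to $X\times Z$ with two ordered marked points and with coloured points. Suppose $Z$ carries invariant divisors $Z_0$, $Z_\infty$ and $\Sigma$. For basis elements $\phi_a,\phi_b$ of the same parity set
\[
V^{ab}=\ev_1^*\big(\xi_a\boxtimes\ell(\mathcal O(Z_0))\big)\cdot\ev_2^*\big(\xi_b\boxtimes\ell(\mathcal O(Z_\infty))\big)\cdot\boldsymbol\xi .
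\]
Here $\boldsymbol\xi$ is the graded tensor product, over the coloured points $x$, of $\ZZ/2$-graded bundles representing $\ev_x^*\xi_{a(x)}$, and $a(x)$ is the colour of $x$.

Equivariant line bundles are classified by integral Borel cohomology \cite{HY}. So we may define a line bundle $\cL$ by
\begin{equation} \label{eq:L}
c_1(\cL)=\pi_*\big(c_1\cup[\Sigma]\big)+\sum_xw_{a(x)}\ev_x^*[\Sigma]\ \in H^2_{\widehat G}(\cT,\ZZ).
\end{equation}
In this formula $\pi_*$ is integration along the universal curve, and a sum over an unordered set is a transfer. The class \eqref{eq:L} is additive when the curve is cut into pieces, and the pieces that we will meet contribute as follows.
\begin{itemize}
\item A piece whose image misses $\Sigma$ contributes nothing.
\item A piece of degree $d$ over a fixed point of $\Sigma$ contributes the $w(d)$-th power of the fiber of $\mathcal O(\Sigma)$ at that point.
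\item A piece without coloured points, constant in $X$ and meeting $\Sigma$ once, contributes $\det T_X$.
\end{itemize}

\subsubsection{\bfseries The shift operator}
Take $Z=\PP^1$, with $S^1$ acting on the tangent line at $0$ by the character $q$. Take $Z_0=\Sigma=\{0\}$ and $Z_\infty=\{\infty\}$. Let $\mathcal G(d)$ be the moduli space of degree $d$ over $X$ and degree one over $\PP^1$. For $k\geq0$ define an even operator $I_k$ by
\[
(I_k(q)\phi_a,\phi_b)=\sum_dQ^d\,\chi_q\big(\mathcal G(d),V^{ab}\otimes\cL^k\big).
\]
By Lemma~\ref{lemma:integral} its entries lie in $\ZZ_p[[q-1]][[Q]]$. Let $L_2$ be the cotangent line at the second marked point, and define an operator $S(q)$ by
\[
(S(q)x,y)=(x,y)+\sum_{d\neq0}Q^d\int_{[I_1\cM_2(d)]^{\vir}}\frac{\ev_1^*x\ \ev_2^*y\ ch_g(\boldsymbol\xi)\,\tau_g(T^{\vir})}{\ell\big(q\,ch_g(L_2^{-1})\big)} .
\]
Its coefficients are rational functions of $q$.

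\begin{lemma} \label{lemma:graph}
We have $I_k=S(q^{-1})^*\,e^{kc_1}\,\sigma^k(S(q))$.
\end{lemma}
\pf We compare the coefficients of $Q^d$ at $q$ of large order, using \eqref{eq:loc}. A fixed curve consists of a line $\{x\}\times\PP^1$, a piece of degree $d_0$ over $0$, and a piece of degree $d_\infty$ over $\infty$. Since $\ell(1)=0$, the insertion vanishes unless the first marked point lies over $0$ and the second over $\infty$.

The circle acts non-trivially on the smoothing lines of the nodes on the line. So these nodes persist on the fixed locus of $\cT$, and Lemma~\ref{lemma:cut} applies. The line is unobstructed. The fixed chart is therefore $\cM_2(d_0)\times_X\cM_2(d_\infty)$, where we put $\cM_2(0)=X$. Its virtual normal bundle is
\[
q+q^{-1}+q\,L_2^{-1}+q^{-1}L_2^{-1},
\]
where the third term comes from the piece over $0$ and the fourth from the piece over $\infty$. Each of these two terms is omitted if its piece has degree zero. The first two terms cancel the factor $\ell(q)\ell(q^{-1})$ of $V^{ab}$. Finally $\cL$ restricts to $\det T_X\otimes q^{w(d_0)}$, and the formula follows. \epf

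In particular $I_0$ has constant term $1$. The matrix
\[
A:=I_0^{-1}I_1=S^{-1}e^{c_1}\sigma(S)
\]
thus has entries in $\ZZ_p[[q-1]][[Q]]$, and
\begin{equation} \label{eq:cocycle}
I_0^{-1}I_k=A\,\sigma(A)\cdots\sigma^{k-1}(A).
\end{equation}

\subsubsection{\bfseries Comparison with the quantum connection}
Put $q=e^z$, and treat $D$ as a symbol with $[D,Q^d]=w(d)Q^d$. Let $\mathfrak a_M$ be the closed ideal generated by $z^M$ and by the $Q^d$ with $|d|\geq M$. The operator $zD+U$ is nilpotent modulo $\mathfrak a_M$, because $U_0$ is nilpotent.

\begin{prop} \label{prop:compare}
For each $M$ and all $p$ that are large enough in terms of $M$,
\[
A\,\exp(zD)\equiv\exp(zD+U)\pmod{\mathfrak a_M}.
\]
\end{prop}
\pf Let $\psi=c_1(L_2)$, and define $S_H(z)$ by
\[
(S_Hx,y)=(x,y)+\sum_{d\neq0}Q^d\Big\langle x,\frac{y}{z-\psi}\Big\rangle_d .
\]
It satisfies Givental's quantum differential equation
\begin{equation} \label{eq:qde}
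S_H^{-1}\circ(zD+c_1)\circ S_H=zD+U .
\end{equation}
To see this in our setting, repeat the computation of Lemma~\ref{lemma:graph} in ordinary equivariant cohomology, with $1$ and $c_1(\cL)$ in place of $\cL^k$. It shows that $S_H(-z)^*S_H(z)$ and $S_H(-z)^*(zD(S_H)+c_1S_H)$ have no pole at $z=0$. Write $S_H=1+z^{-1}S_1+\cdots$. Then the first expression equals $1$ and the second equals $c_1+D(S_1)$, which is $U$ by the divisor axiom.

Exponentiating \eqref{eq:qde} gives $\exp(zD+U)=S_H^{-1}e^{c_1}\sigma(S_H)\exp(zD)$. It remains to compare $S$ with $S_H$. Only finitely many spaces $\cM_2(d)$ have $|d|<M$. For large $p$ their automorphism groups have order prime to $p$, so that $I_1\cM_2(d)=\cM_2(d)$. Their virtual complex dimensions are less than $p-1$, so $\tau$ may be replaced by $1$. Moreover
\[
\frac1{\ell(e^{z-\psi})}=\frac1{z-\psi}+O\big((z-\psi)^{p-2}\big).
\]
Thus in degrees $|d|<M$ we have $S=S_H+O(z^{p-C})$, and the poles of $S_H^{\pm1}$ have order at most $C$, for a constant $C$ independent of $p$. The proposition follows. \epf

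\subsection{\bfseries The spectrum at a root of unity} \label{ssec:root}

Let $\zeta$ be a primitive $p$-th root of unity. At $q=\zeta$ we have $\sigma^p=1$. Put
\[
\Psi(\zeta)=A\,\sigma(A)\cdots\sigma^{p-1}(A)\big|_{q=\zeta}.
\]
By \eqref{eq:cocycle} we have $I_{pk}(\zeta)=I_0(\zeta)\Psi(\zeta)^k$. The entries of $\Psi(\zeta)$ lie in $\ZZ_p[\zeta][[Q]]$, so over $\ZZ_p[[Q]]$ one would only expect it to satisfy an equation of degree $(p-1)N$. The main geometric point of the paper is a bound that is independent of $p$.

\begin{prop} \label{prop:spectrum}
For every homomorphism from $\ZZ_p[[Q]]$ to a field $K$ of characteristic zero, the image of $\Psi(\zeta)$ is annihilated by a non-zero polynomial of degree at most $2N$ with coefficients in $K$.
\end{prop}
\pf Let $Z$ be the blow-up of $\PP^1\times\PP^1$, with coordinates $(y,b)$, at the points $(\eta,0)$, $\eta\in\mu_p$. The group $\mu_p\times S^1$ acts by $(y,b)\mapsto(\zeta y,qb)$. Let $Z_0$, $Z_\infty$ and $\Sigma$ be the proper transforms of $\{y=0\}$, $\{y=\infty\}$ and $\{y^p=1\}$.

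The fiber $b=0$ consists of a central curve and the exceptional curves $E_\eta$. The circle fixes the central curve pointwise and rotates each $E_\eta$. The divisor $\Sigma$ misses the central curve, and meets $E_\eta$ at the fixed point away from it. We call this point the {\em\bfseries tip} of $E_\eta$.

Let $\mathcal W(d)$ be the moduli space of stable maps to $X\times Z$ that have degree $d$ over $X$ and the class of a fiber of $b$ over $Z$. Define $W_k$ by
\[
(W_k(\zeta,q)\phi_a,\phi_b)=\sum_dQ^d\,\chi_{(\zeta,q)}\big(\mathcal W(d),V^{ab}\otimes\cL^k\big).
\]
By Lemma~\ref{lemma:integral} its entries lie in $\ZZ_p[\zeta][[q-1]][[Q]]$. We compute it for $\zeta\neq1$ and $q$ of large order, working in degrees $|d|<M$ for an arbitrary $M$. Each curve maps onto one fiber of $b$, with degree one on every component. By \eqref{eq:loc} only the fibers $b=\infty$ and $b=0$ contribute.

\medskip
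\noindent{\em The fiber $b=\infty$.} By Lemma~\ref{lemma:cut}(b) the fixed chart is $\mathcal G(d)$, and its normal bundle is the character $q^{-1}$. The invariant function $1-y^{-p}$ identifies $\mathcal O(\Sigma)$ with $\mathcal O(pZ_0)$ near this fiber. So $\cL$ restricts to the $p$-th power of the line bundle used on $\mathcal G(d)$. The contribution is $I_{pk}(\zeta)/\ell(q^{-1})$.

\medskip
\noindent{\em The fiber $b=0$.} On an $S^1$-fixed curve, the component covering $E_\eta$ is constant in $X$, with value $x_\eta$ say. The part of the curve over the tip of $E_\eta$ is a {\em\bfseries tail}, and the complement of the tails is the {\em\bfseries body}. Since $\zeta$ permutes the tips cyclically, on $I_{(\zeta,q)}$ all tails have the same degree $d'$, and the two ordered points lie on the body. By the rules of section~\ref{sssec:insertions},
\begin{equation} \label{eq:Ltails}
\cL=\bigotimes_{\eta\in\mu_p}\Big(\det T_X|_{x_\eta}\otimes q^{-w(d')}\Big).
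\end{equation}
So $\cL$ depends on the body only through the points $x_\eta$.

Suppose $d'\neq0$. The smoothing line of the node at a tip is $q^{-1}L_1^{-1}$, where $L_1$ is the cotangent line of the tail. It has non-zero weight, so Lemma~\ref{lemma:cut} applies. It presents the relevant stratum as
\[
\mathcal B\times_{X^{\mu_p}}\cM_1(d')^{\mu_p},
\]
where $\mathcal B$ is the space of bodies with a marked point near each tip. It does not depend on $d'$. If the tail is a single coloured point, the same description holds with $\cM_1(d')=X$ and with no smoothing line. Passing to $I_{(\zeta,q)}$ we get a fiber product, over the diagonal $X\subset X^{\mu_p}$, of certain components of $I_{(\zeta,q)}\mathcal B$ with $I_\zeta(\cM_1(d')^{\mu_p})$.

The integrand is a product of a class on the first factor and a class on the second. We put in the second class the virtual tangent bundles of the tails, their coloured insertions, the smoothing lines, and $\cL^k$. Push this class forward to $X$, multiply by $Q^{pd'}$, and sum over $d'\neq0$. We obtain a vector $J_k(q)\in H\otimes\overline\QQ_p[[Q]]$.

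{\em This vector does not depend on $\zeta$.} Indeed, all the bundles used on $\cM_1(d')^{\mu_p}$ are equivariant for the full symmetric group of the set $\mu_p$. In that group the elements $\zeta\neq1$ are all conjugate, because they are $p$-cycles, and conjugation acts trivially on the diagonal $X$.

The remaining integral over bodies is a linear function of $J_k$, and this function does not depend on $k$. The terms with $d'=0$ are likewise a linear function of $e^{pkc_1}\in H$, by \eqref{eq:Ltails}.

\medskip
\noindent{\em Conclusion.} Adding the two fibers, we get
\[
Y_k(\zeta,q):=\ell(q^{-1})W_k(\zeta,q)-I_{pk}(\zeta)=\Theta(\zeta,q)\big(e^{pkc_1},J_k(q)\big),
\]
where $\Theta(\zeta,q)$ is a linear map on a free module of rank $2N$, independent of $k$. Form a matrix with columns indexed by $k=0,\dots,2N$, whose $k$-th column lists the entries of $Y_k(\zeta,q)$ for {\em all} $\zeta\neq1$. Since the argument of $\Theta$ does not depend on $\zeta$, this matrix factors through a module of rank $2N$. Its maximal minors therefore vanish in degrees $|d|<M$, for all $q$ of large order.

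The minors lie in $\ZZ_p[\mu_p][[q-1]][[Q]]$, so they vanish identically, and we may put $q=1$. There $\ell(q^{-1})=0$ and $Y_k=-I_0(\zeta)\Psi(\zeta)^k$. As $I_0(\zeta)$ is invertible, the matrix with columns $(\Psi(\zeta)^k)_{\zeta\neq1}$ also has vanishing maximal minors.

Finally write $\Psi(\zeta)^k=\sum_{j=0}^{p-2}\zeta^j\Psi_{k,j}$, where the $\Psi_{k,j}$ have entries in $\ZZ_p[[Q]]$ and are the same for all $\zeta\neq1$. The Vandermonde matrix $(\zeta^j)$ is invertible. Hence the matrix with columns $(\Psi_{k,j})_j$ has vanishing maximal minors, and its columns are linearly dependent over $K$. A linear dependence is the required polynomial. \epf

\section{Formal type and ramification} \label{sec:formal}

\subsection{\bfseries Twisted norms}

Let $F'$ be a complete valued field containing a primitive $p$-th root of unity $\zeta$. Normalize its valuation by $v(p)=p-1$, so that $v(\zeta-1)=1$. For $e$ prime to $p$, let $\fB=F'\langle s^{\pm1/e}\rangle$ be the ring of Laurent series whose coefficients tend to zero, with the Gauss valuation. The symbol $O[r]$ will stand for an element, a matrix or an operator of valuation at least $r$.

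Let $\sigma(s^k)=\zeta^ks^k$ for $k\in\frac1e\ZZ$, where the exponent of $\zeta$ is read modulo $p$. Then $\sigma^p=1$ and $\sigma=1+O[1]$. For a matrix $B$ over $\fB$ put
\[
\Nm(B)=B\,\sigma(B)\cdots\sigma^{p-1}(B)=(B\sigma)^p .
\]
Replacing $B$ by $G^{-1}B\sigma(G)$ conjugates $\Nm(B)$. Eigenvalues will be taken in an algebraic closure of the completed fraction field of $\fB$.

\begin{lemma} \label{lemma:norm}
{\em\bfseries (a)} If $Y=O[7/4]$, then $\Nm(1+Y)=1+O[p+3/4]$.

\noindent{\em\bfseries (b)} If $y\in\fB$ and $0<v(y)<1$, then $v(\Nm(1+y)-1)=p\,v(y)$.
\end{lemma}
\pf (a) Write $\sigma=1+P$ and $(1+Y)\sigma=1+P'$. Then $P$ and $P'$ are $O[1]$, and $P'-P=O[7/4]$. So $P'^k-P^k=O[k+3/4]$. Now expand $(1+P')^p-(1+P)^p$, and use that $\binom pk=O[p-1]$ for $0<k<p$.

(b) Here $P'=y+O[1]$. So $P'^p=y^p+O[(p-1)v(y)+1]$, and the other terms of $(1+P')^p-1$ are $O[p-1+v(y)]$. Both errors have valuation greater than $p\,v(y)$. \epf

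The next lemma shows that knowing a matrix to precision $7/4$ can determine the eigenvalues of its norm to precision $p+3/4$. This is why an approximation of fixed order is enough.

\begin{lemma} \label{lemma:split}
Let $a_1,\dots,a_N\in\fB$ satisfy $v(a_i-1)>0$. Assume that every pair $(i,j)$ satisfies one of the following:
\begin{itemize}
\item[{\em (i)}] $a_j=\zeta^ka_i+O[7/4]$ for some integer $k$;
\item[{\em (ii)}] the operator $a_i\sigma-a_j$ on $\fB$ has an inverse that is $O[-5/4]$.
\end{itemize}
If $B=\op{diag}(a_i)+O[7/4]$, then the eigenvalues of $\Nm(B)$ are $\Nm(a_i)\big(1+O[p+3/4]\big)$, $i=1,\dots,N$.
\end{lemma}
\pf Condition (i) is an equivalence relation. A gauge transformation by $\op{diag}(s^{k_i})$ multiplies $a_i$ by $\zeta^{k_i}$, and it preserves $\Nm(a_i)$ and condition (ii). Changing $a_i$ by $O[7/4]$ also preserves (ii), and it changes $\Nm(a_i)$ by $O[p+3/4]$. So we may assume that $a_i=a_j$ for equivalent indices.

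Write $B=a+Y$ with $a=\op{diag}(a_i)$. Let the subscripts $\mathrm d$ and $\mathrm o$ denote the block diagonal and the off-diagonal part with respect to the equivalence classes. We look for an off-diagonal $P$ and a block diagonal $Y'$ with $B(1+\sigma(P))=(1+P)(a+Y')$. This amounts to
\[
Y'=\big[Y(1+\sigma(P))\big]_{\mathrm d},\qquad a\,\sigma(P)-Pa=PY'-\big[Y(1+\sigma(P))\big]_{\mathrm o}.
\]
By (ii), the left side of the second equation is an operator in $P$ whose inverse is $O[-5/4]$. Applying this inverse gives a contraction of the ball $v(P)\geq1/2$. So a solution exists, and $Y'=O[7/4]$. Now apply Lemma~\ref{lemma:norm}(a) to each block. \epf

\subsection{\bfseries Proof of the main theorem}

\subsubsection{\bfseries The formal normal form}
Put $x=u^{-1}$ and $D=x\frac{\partial}{\partial x}$. Then $-u\nabla_{\frac{\partial}{\partial u}}$ is the operator $\mathcal D=D+xU_\rho-\Gr$. By the Turrittin-Levelt theorem \cite{Le}, for some even $e$ it is gauge equivalent over $\Lambda((x^{-1/e}))$ to
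\[
D+\Delta+\nu,\qquad\Delta=\op{diag}(\lambda_1,\dots,\lambda_N),\quad\lambda_i\in\Lambda[x^{1/e}],
\]
where $\nu$ is constant and strictly upper triangular. The $\lambda_i$ have degree at most $1$ in $x$, and their coefficients of $x$ are the eigenvalues of $U_\rho$.

\begin{prop} \label{prop:differences}
If $\lambda_i-\lambda_j$ has degree less than $1$, then it is a rational number.
\end{prop}

\noindent{\bfseries Proof of Theorem~\ref{theo:main}.} The Galois group of $x^{1/e}$ permutes the non-constant parts of the $\lambda_i$. If some $\lambda_i$ contained a fractional power of $x$, then its difference with a conjugate would have degree strictly between $0$ and $1$. So Proposition~\ref{prop:differences} gives $\lambda_i=c_ix+\alpha_i$, with $\alpha_i-\alpha_j\in\QQ$ whenever $c_i=c_j$.

Now split $\mathcal D$ over $\Lambda[[u]]$ along the generalized eigenspaces of $U_\rho$, and let $\pi_c$ be the projector for the eigenvalue $c$. After we subtract $cx$, the corresponding summand becomes regular on a ramified cover, and so it is regular. The exponent of its determinant is $-\op{tr}(\pi_c\Gr)$. This trace is zero, because $\pi_c$ is self-adjoint and $\Gr$ is skew-adjoint. Thus the exponents of the summand have rational sum and rational differences. Hence they are rational. \epf

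It remains to prove Proposition~\ref{prop:differences}. Suppose that it fails for $\lambda_1-\lambda_2$. There are two cases:
\begin{description}
\item[(fractional)] $\lambda_1-\lambda_2$ has degree $r$ with $0<r<1$;
\item[(irrational)] $\lambda_1-\lambda_2$ is a constant in $\Lambda\smallsetminus\QQ$.
\end{description}

\subsubsection{\bfseries Passing to a $p$-adic field}
We make five choices, in the following order.

\medskip
\noindent{\bfseries (1) Truncation in $x$.} Truncate the gauge transformation and its inverse to matrices $g,h$ of Laurent polynomials in $x^{1/e}$, so that
\begin{equation} \label{eq:trunc}
hg=1+O(x^{-2N-4}),\qquad h\,\mathcal D(g)=\Delta+\nu+O(x^{-2N-4}).
\end{equation}
Let $\mathfrak F\subset\Lambda$ be a finite set that contains:
\begin{itemize}
\item all coefficients of $g$, $h$, $U_\rho$, $\nu$, the $\lambda_i$, the $\lambda_i-\lambda_j$, and the error terms in \eqref{eq:trunc};
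\item the $t_a$, and the values of $\rho^{\pm1}$ on a basis of $H_2(X,\ZZ)/\text{torsion}$;
\item with each element $a$, also $a-a^0$, where $a^0\in\CC$ is the coefficient of $T^0$ in $a$.
\end{itemize}

\noindent{\bfseries (2) The size of $T$.} Let $\Xi\subset\mathbb R$ be the $\QQ$-span of all exponents of $T$ that occur in $\mathfrak F$. It is countable. Choose $\delta>0$ such that $\delta\Xi\cap\QQ=0$, and such that $\delta|\op{val}a|\leq1/(8e)$ for all non-zero $a\in\mathfrak F$.

\medskip
\noindent{\bfseries (3) The order of approximation.} Choose a large $M$.

\medskip
\noindent{\bfseries (4) Truncation in $T$.} Choose $M'$ large in terms of $M$. Let $R\subset\CC$ be a finitely generated ring that contains the coefficients of $T^\xi$, $\xi\leq M'$, in the elements of $\mathfrak F$, and the inverses of those that are non-zero. After a localization we may assume that $R$ is smooth over $\ZZ$.

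\medskip
\noindent{\bfseries (5) The prime.} Choose a large $p$ and a homomorphism $R\to\overline{\mathbb F}_p$. If $\lambda_1-\lambda_2$ lies in $\CC\smallsetminus\QQ$, we also require its image to lie outside $\mathbb F_p$. This is possible for infinitely many $p$: for an algebraic number by Chebotarev's theorem, and for a transcendental one because the map $\op{Spec}R\to\mathbb A^1_\ZZ$ that it defines is dominant. By smoothness the homomorphism lifts to the Witt ring $\mathbb W=W(\overline{\mathbb F}_p)$.

\medskip
Give the group ring $\mathbb W[T^\Xi]$ the Gauss valuation with $v(p)=p-1$ and $v(T^\xi)=\delta\xi$, and let $F$ be its completed fraction field. Then
\begin{equation} \label{eq:values}
v(F^\times)=(p-1)\ZZ\oplus\delta\Xi .
\end{equation}
Put $z=\ell(\zeta)$, so that $v(z)=1$, and let $F'=F(\zeta,z^{1/e})$. Let $\fB$ be as above, and put $x=s/z$. Then $v(x)=-1$, and $D=s\frac\partial{\partial s}$ is an operator that is $O[0]$.

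We send each element of $\mathfrak F$ to $F$ by truncating at $T^{M'}$ and applying $R\to\mathbb W$, and we keep the same notation for the image. Then $v(a)=\delta\op{val}a$. Each of the finitely many polynomial identities that we use among these elements remains true up to an error that is as small as we like when $M'$ is large.

The truncated values of $\rho$ on the basis, together with the truncated $t_a$, define a continuous homomorphism
\[
\ZZ_p[[Q]]\to F\langle s^{\pm1}\rangle,\qquad Q^d\mapsto\rho(d)s^{w(d)} .
\]
It is compatible with $D$ and, at $q=\zeta$, with $\sigma$. Write $U(s)$, $A$ and $\Psi=\Nm(A)$ for the images of $U$, $A|_{q=\zeta}$ and $\Psi(\zeta)$.

\subsubsection{\bfseries Diagonalizing the difference operator}
By \eqref{eq:homog}, conjugation by $s^{\Gr}$ turns $zD+U(s)$ into $z\mathcal D$. Put
\[
G=s^{-\Gr}\,g\,\op{diag}(z^2,z^4,\dots,z^{2N}).
\]
By \eqref{eq:trunc} this matrix is invertible over $\fB$. The valuations of $G^{\pm1}$ have a lower bound that is independent of $M$, $M'$ and $p$. The last factor of $G$ multiplies the entries of $\nu$ by positive powers of $z^2$, and lowers the valuation of the error terms by less than $2N$. Hence
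\begin{equation} \label{eq:diagD}
G^{-1}\circ(zD+U(s))\circ G=z(D+\Delta)+O[2].
\end{equation}
Note that $z(D+\Delta)$ has positive valuation. This follows from the choice of $\delta$, since the eigenvalues of $U_\rho$ have positive valuation.

Choose $k_0$ with $(zD+U)^{k_0}\equiv0\pmod{\mathfrak a_M}$, and let $\op{Exp}(y)=\sum_{k\leq k_0}y^k/k!$. For large $p$ this polynomial has $p$-integral coefficients. Since $\ell(q)\equiv\log q$ modulo $(q-1)^p$, we have $\sigma=\sum_{k<M}(zD)^k/k!+O[M]$ on $\fB$. Elements of $\mathfrak a_M$ with integral coefficients specialize to $O[\min(M,\delta cM)]$. We take $M$ in (3) so large that such errors remain $O[2]$ after conjugation by $G$. Then Proposition~\ref{prop:compare} and \eqref{eq:diagD} give
\[
G^{-1}\circ A\sigma\circ G=\op{Exp}\big(z(D+\Delta)\big)+O[2],\qquad\big(z(D+\Delta)\big)^{k_0}=O[2].
\]
Applying the first identity to constant vectors, we find
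\[
G^{-1}A\,\sigma(G)=\op{diag}(a_i)+O[2],\qquad a_i:=\op{Exp}\big(z(D+\lambda_i)\big)\cdot1 .
\]
We now check the hypothesis of Lemma~\ref{lemma:split} for each pair $(i,j)$.

Suppose first that $\lambda_i-\lambda_j$ has leading term $bx^r$ with $r>0$. By the choice of $\delta$ this term dominates the others in $\fB$. Since $a_i=\op{Exp}(z\lambda_i)+O[1]$, we get
\begin{equation} \label{eq:gap}
a_i-a_j=b\,z^{1-r}s^r(1+\varepsilon),\qquad v(\varepsilon)>0 .
\end{equation}
This is a unit of $\fB$, and its valuation $1-r+v(b)$ lies in $(0,1)$. As $a_i\sigma-a_j=(a_i-a_j)+O[1]$, condition (ii) holds.

Suppose next that $\lambda_i-\lambda_j=\alpha$ is constant. Then $v(z\alpha)\geq7/8$, and so
\begin{equation} \label{eq:ratio}
a_i=(1+z\alpha)a_j+O[7/4].
\end{equation}
The operator $(1+z\alpha)\sigma-1$ is diagonal on monomials. Its eigenvalues are
\begin{equation} \label{eq:eigen}
(1+z\alpha)\zeta^k-1=z(\alpha+k)+O[7/4],\qquad k=0,\dots,p-1 .
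\end{equation}
We have $v(\alpha+k)=\min\big(v(\alpha^0+k),v(\alpha-\alpha^0)\big)$. The first of these two numbers is $0$ or at least $p-1$. The second is infinite, or it lies in $\delta\Xi$ and is at most $1/8$. So there are two possibilities. Either $\alpha=\alpha^0$ and $\alpha^0$ reduces into $\mathbb F_p$, and then (i) holds. Or all the $v(\alpha+k)$ lie in $\delta\Xi$ and are at most $1/8$, and then (ii) holds.

\subsubsection{\bfseries The contradiction}
By Lemma~\ref{lemma:split}, the matrix $\Psi$ has eigenvalues $\psi_1,\psi_2$ with
\[
\psi_1/\psi_2=\Nm(a_1/a_2)+O[p+3/4].
\]
In the fractional case, \eqref{eq:gap} and Lemma~\ref{lemma:norm}(b) show that $\Nm(a_1/a_2)-1$ has valuation $p(1-r)+p\,v(b)$, which is less than $p$.

In the irrational case, choice (5) puts the pair $(1,2)$ in the second of the two possibilities above. By \eqref{eq:ratio} and Lemma~\ref{lemma:norm}(a) we have $\Nm(a_1/a_2)=(1+z\alpha)^p+O[p+3/4]$. Multiplying the numbers \eqref{eq:eigen}, we see that $(1+z\alpha)^p-1$ has valuation $p+\sum_kv(\alpha+k)$. At most one term of the sum is positive, so this valuation is at most $p+1/8$.

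In both cases the error term is negligible, and
\begin{equation} \label{eq:final}
v(\psi_1/\psi_2-1)\in p\,\theta+\delta\Xi,\qquad\text{with }\ \theta\in\tfrac1e\ZZ,\quad0<\theta\leq1 .
\end{equation}

On the other hand, apply Proposition~\ref{prop:spectrum} to the fraction field $K$ of $F\langle s^{\pm1}\rangle$, whose value group is \eqref{eq:values}. It shows that $\psi_1/\psi_2-1$ has degree at most $4N^2$ over $K$. So $(4N^2)!$ times its valuation lies in $(p-1)\ZZ\oplus\delta\Xi$. Since $\delta\Xi\cap\QQ=0$, comparison with \eqref{eq:final} shows that $p-1$ divides the positive integer $(4N^2)!\,e\theta$. This integer is at most $(4N^2)!\,e$, and $e$ was fixed before $p$ was chosen. For large $p$ we have a contradiction. This proves Proposition~\ref{prop:differences}, and with it Theorem~\ref{theo:main}. \epf

\end{document}
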